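\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem,fullpage,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{ass}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\bC}{\mathbb C}\newcommand{\bF}{\mathbb F}\newcommand{\bM}{\mathbb M}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}
\newcommand{\bbM}{\mathbf M}\newcommand{\bbH}{\mathbf H}
\newcommand{\sG}{\mathscr G}\newcommand{\sX}{\mathscr X}\newcommand{\sA}{\mathscr A}
\newcommand{\cG}{\mathcal G}\newcommand{\cD}{\mathcal D}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}\newcommand{\cU}{\mathcal U}
\newcommand{\fg}{\mathfrak g}\newcommand{\fh}{\mathfrak h}
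\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}\DeclareMathOperator{\Def}{Def}\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\KS}{KS}\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\Hol}{Hol}
\newcommand{\der}{\mathrm{der}}\newcommand{\geo}{\mathrm{geo}}\newcommand{\ad}{\mathrm{ad}}
\newcommand{\perf}{\mathrm{perf}}

\begin{document}
\title{$p$-adic monodromy and Tate-linear $p$-divisible groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a form of Chai's Tate-linear conjecture in which neither the moduli space nor the abelian scheme is given. Consider a $p$-divisible group with everywhere injective Kodaira--Spencer map on a smooth projective variety $X$ over a finite field of odd characteristic. Suppose that it is Tate-linear and $p$-integral at one ordinary point. We show that (\textbf{A}) a finite \'etale cover of $X$ lifts canonically to a compact Hermitian locally symmetric variety, and that (\textbf{B}) for monodromy of higher rank and of type $A$, $B$ or $C$, this variety is arithmetic and the $p$-divisible group comes from an abelian scheme. The lift is algebraized by a general theorem: (\textbf{C}) a $p$-divisible group with semisimple isocrystal, which varies along every curve, has ample Hodge line bundle.
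\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The formal neighborhood of an ordinary point of the Siegel moduli space in characteristic $p$ is a formal torus. Chai conjectured that a subvariety whose germ is a formal subtorus is the reduction of a Shimura subvariety \cite{Ch03}. Jiang related this to a Mumford--Tate conjecture in characteristic $p$, and proved it for proper subvarieties with unramified $p$-adic monodromy \cite{J25}.

The hypothesis of Chai's conjecture mentions only the $p$-divisible group, so it makes sense for families that are not known to come from abelian varieties. Deciding which families do come from abelian varieties is the function field analogue of Honda--Tate theory. For the cases that are known in rank two, by Drinfeld's automorphic construction, see \cite{KP}. In this paper we start from a bare $p$-divisible group, and we use Tate-linearity to construct both the Shimura variety and the abelian scheme.

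Throughout, $p>2$, $\bF=\overline{\bF}_p$, $W=W(\bF)$ and $K=W[1/p]$. Let $X_0$ be a smooth projective geometrically connected variety of dimension $d\geq1$ over $\bF_q$, let $X=X_{0,\bF}$, and let $\sG$ be a $p$-divisible group on $X_0$. Write $\bbM$ for its contravariant Dieudonn\'e crystal on $X$, and $\bM$ for the associated $F$-isocrystal. Let $\Fil^1\subseteq\bbM_X$ be the Hodge bundle and put $\lambda=\det\Fil^1$.

If $x\in X(\bF)$ is ordinary, put $\Lambda_i=\bbM_x^{F=p^i}$ and $\Lambda=\Lambda_0\oplus\Lambda_1$. Let $\mu$ be the cocharacter of $\GL(\Lambda)$ of weight $i$ on $\Lambda_i$. The monodromy group of $\bM$ is a $\bQ_p$-subgroup $G\subseteq\GL(\Lambda_{\bQ_p})$ through which $\mu$ factors; see \S\ref{sub:monodromy}.

\begin{defn}\label{def:main}
We say that $\sG$ is
\begin{enumerate}
\item \textbf{immersive}, if $X^{/y}\to\Def(\sG_y)$ is a closed immersion for every $y\in X(\bF)$. Equivalently, the Kodaira--Spencer map $\KS:T_X\to\mathcal Hom(\Fil^1,\bbM_X/\Fil^1)$ is injective on every fiber;
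\item \textbf{Tate-linear at} an ordinary point $x$, if $X^{/x}$ maps isomorphically onto a formal subtorus of the Serre--Tate torus $\Def(\sG_x)$;
\item \textbf{$p$-integral at} an ordinary point $x$, if the Zariski closure of $G^\circ$ in $\GL(\Lambda)$ is a reductive group scheme over $\bZ_p$.
\end{enumerate}
\end{defn}
The first condition replaces the embedding of $X$ in a moduli space. The third is modeled on the notion of the same name in \cite[\S6]{J25}.

\subsection{Main results}
Fix an embedding $\overline K\hookrightarrow\bC$. Let $H$ be the product of the simple factors of $G^{\circ,\ad}_\bC$ on which $\mu$ is non-trivial. Since $\mu$ is minuscule, the pair $(H,\mu)$ determines a bounded symmetric domain $\cD$.

\begin{theorem}[$=$ Proposition~\ref{prop:lift} $+$ Theorem~\ref{thm:unif}]\label{thmA}
Suppose that $\sG$ is immersive, and that it is Tate-linear and $p$-integral at one ordinary point. Replace $X$ by a finite \'etale cover on which $G$ is connected. Then $(X,\sG)$ lifts canonically to a $p$-divisible group on a smooth projective $W$-scheme $\sX$, and
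\[
\sX(\bC)\simeq\Gamma\backslash\cD
\]
for a torsion-free cocompact lattice $\Gamma\subseteq\mathrm{Aut}(\cD)^\circ$. If no factor of $\cD$ is a complex ball, then $\Gamma$ is arithmetic.
\end{theorem}

\begin{theorem}[$\subseteq$ Theorem~\ref{thm:existence}]\label{thmB}
Keep the assumptions of Theorem~\ref{thmA}. Suppose that $\mu$ is non-trivial on every simple factor of $G^{\circ,\ad}_\bC$, and that each factor is of type $B_n$ or $C_n$ with $n\geq2$, or of type $A_{a+b-1}$ with $\mu$ of signature $(a,b)$, where $a,b\geq2$. Then there are a smooth projective alteration $X'\to X$ and an abelian scheme $B/X'$ such that $\sG_{X'}$ is, up to isogeny, a direct factor of $B[p^\infty]$.
\end{theorem}

No polarization, no $l$-adic companion, and no rationality property of Frobenius eigenvalues is assumed in these theorems. Nor do we assume that $X$ has a non-ordinary point, or that $\lambda$ has any positivity. For an abelian scheme, the ampleness of $\lambda$ is inherited from the moduli space. Here it follows from the next result, which does not require Tate-linearity.

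\begin{theorem}[$=$ Theorem~\ref{thm:ample}]\label{thmC}
Suppose that $\bM$ is semisimple. Suppose also that for every non-constant map from a smooth projective curve $C$ to $X$ and every $c\in C(\bF)$, the group $\sG$ is non-constant over $C^{/c}$. Then $\lambda$ is ample.
\end{theorem}

Theorem~\ref{thmC} fails without semisimplicity (Example~\ref{ex:abelian}), and the lattice in Theorem~\ref{thmA} can be non-arithmetic when $\cD$ is a ball (Example~\ref{ex:ball}).

These results fall short of a general Honda--Tate theorem over function fields. We do not treat families that are not immersive or not Tate-linear. We also do not treat non-proper bases or monodromy that is not $p$-integral, so Chai's conjecture in full is not a consequence.

\subsection{Strategy and earlier work}
The proof has four steps.
\begin{enumerate}
\item Generalized Hasse invariants reduce Theorem~\ref{thmC} to curves on which $\lambda$ has degree zero. On such a curve the Newton polygon is constant, and the theory of weights then forces $\sG$ to be formally constant.
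\item The integral $G$-structure at one point spreads to all of $X$, because the quotient of $\GL(\Lambda)$ by a reductive subgroup is affine. Tate-linearity makes this structure versal, so $X$ has a unique lift that preserves it.
\item The generic fiber is uniformized by its K\"ahler--Einstein metric.
\item In higher rank, rigidity identifies the crystalline connection with an automorphic one. This yields an abelian scheme in characteristic $0$, which we reduce modulo $p$.
\end{enumerate}

The closest earlier results concern curves. Xia lifted a curve carrying a versal $p$-divisible group of height two \cite{Xia}, and Krishnamoorthy used this, together with work of Mochizuki, to characterize Shimura curves in characteristic $p$ \cite{Kr}. The lifting argument in step (2) is the higher dimensional form of Xia's. For subvarieties of the Siegel space, the integral structure and the lift were obtained in \cite[\S6]{J25} through relative $p$-adic Hodge theory; our argument avoids that theory. The comparison between Serre--Tate subtori and unipotent subgroups of $G$ goes back to \cite{Ch03} and rests, as in \cite{J25}, on D'Addezio's parabolicity theorem \cite{DA23}. See \cite{Gr} for Tate-linearity on other central leaves. Step (1) builds on the ``Raynaud trick'' of \cite{Oort}. Step (3) is the argument of Yau, Kobayashi--Ochiai and Simpson \cite{Yau,KO,Si}, which we include in the form that we need.

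\subsection{Organization of the paper}
Section~\ref{sec:prelim} collects the results that we quote. Theorem~\ref{thmC} is proved in Section~\ref{sec:ample}, Theorem~\ref{thmA} in Sections~\ref{sec:lift} and~\ref{sec:unif}, and Theorem~\ref{thmB} in Section~\ref{sec:existence}. Section~\ref{sec:examples} contains the two examples.

\section{Preliminaries}\label{sec:prelim}
We use freely that $p$-divisible groups are equivalent to Dieudonn\'e crystals over a smooth $\bF$-variety and over $\bF[[u]]$; see \cite{dJ}.

\subsection{Canonical coordinates}\label{sub:ST}
Let $x$ be ordinary. The Serre--Tate torus has cocharacter lattice $\Hom(\Lambda_1,\Lambda_0)\subseteq\End(\Lambda)$. Let $N$ be a saturated sublattice with basis $n_1,\dots,n_r$. The corresponding formal subtorus over $W$ has coordinate ring $A_N=W[[q_1-1,\dots,q_r-1]]$. By \cite{DI,Katz}, the value on $A_N$ of the Dieudonn\'e crystal of the universal deformation is
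\begin{equation}\label{eq:ST}
\Lambda\otimes A_N,\qquad \Fil^1=\Lambda_1\otimes A_N,\qquad \nabla=d+\sum_i n_i\otimes d\log q_i .
\end{equation}

\subsection{Isocrystals and their monodromy}\label{sub:monodromy}
Let $x$ be ordinary. On the Tannakian category of $F$-isocrystals on $X$ generated by $\bM$, the rule $\mathbb E\mapsto\bigoplus_i\mathbb E_x^{F=p^i}$ is a fiber functor over $\bQ_p$. We let $G$ be its automorphism group. The grading by $i$ is the cocharacter $\mu$, and we write $\Lie G=\fg^{-1}\oplus\fg^0\oplus\fg^1$ for the weight decomposition. Let $G^\geo\subseteq G_K$ be the monodromy group of the underlying isocrystal.

We need the following facts. For (M1) and (M2), see \cite{Ked,DA20}.
\begin{enumerate}[label=(M\arabic*)]
\item\label{M1} The group $G$ becomes connected on a finite \'etale cover. The neutral component of $G^\geo$ is unchanged by alterations, and by restriction to a dense open subset as an overconvergent object. Restriction of convergent $F$-isocrystals to a dense open subset is fully faithful.
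\item\label{M2} An $F$-isocrystal with constant Newton polygon has a slope filtration. Unit-root $F^b$-isocrystals correspond to continuous representations of $\pi_1$ over $\bQ_{p^b}$.
\item\label{M3} An $F$-isocrystal on a smooth variety over $\bF_q$, overconvergent if the variety is not proper, is semisimple as an isocrystal if and only if it is a direct sum of $\iota$-pure objects \cite[\S3.5]{DA20}. Hence this property is preserved by arbitrary pullback to smooth varieties, and it holds for the isocrystal of an abelian scheme.
\end{enumerate}

Over $\bF$, an $F$-isocrystal is semisimple if and only if its underlying isocrystal is. Indeed, the socle of the isocrystal is stable under Frobenius. Conversely, a splitting can be made Frobenius equivariant, because $F-1$ is surjective on every $F$-isocrystal over the point $\bF$.

Suppose that $G$ is connected and reductive. Then $G^\geo$ is reductive, so it is the fixer of its invariant tensors. These span constant $F$-isocrystals with integral slopes, on which $G$ acts through characters. Therefore
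\begin{equation}\label{eq:der}
G^\der_K\subseteq G^\geo .
\end{equation}
Applying \cite[Theorem 1.1.1]{DA23} and \cite[Theorem II]{DvH} to the ordinary locus gives the following.
\begin{enumerate}[label=(M\arabic*),resume]
\item\label{M4} If $G$ is connected and reductive, then the monodromy group of the isocrystal $\bM$ restricted to $X^{/x}$ is $\exp(\fg^{-1}_K)$, the unipotent radical of the stabilizer of the slope filtration.
\end{enumerate}

\subsection{Hasse invariants}
A vector bundle on a smooth projective curve over $\bF$ is \textbf{numerically flat} if it is strongly semistable of degree $0$. Such bundles are closed under kernels, cokernels, extensions and Frobenius pullback.

\begin{proposition}\label{prop:hasse}
Let $\sG$ be a $p$-divisible group on an integral $\bF$-variety $Z$.
\begin{enumerate}
\item Some positive power of $\lambda$ has a non-zero section. In particular, the Hodge line bundle of a $p$-divisible group on a projective variety is nef.
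\item If $Z$ is a smooth projective curve and $\deg\lambda=0$, then $\bbM_Z$ is numerically flat.
\end{enumerate}
\end{proposition}
\begin{proof}
The group $\sG'=\sG\times\sG^\vee$ is principally quasi-polarized. Its Hodge line bundle is $\lambda^2\otimes(\det\bbM_Z)^{-1}$. The bundle $\det\bbM_Z$ is torsion, since the Hodge and conjugate filtrations identify it with its Frobenius pullback. On the closure of each Ekedahl--Oort stratum in the stack of symplectic $F$-zips, a power of the Hodge line bundle has a section whose non-vanishing locus is exactly that stratum \cite{GK,Boxer}. Pulling back the section for the stratum of the generic point of $Z$ proves (1).

In (2), this section vanishes nowhere, so $Z$ lies in a single stratum. The canonical filtration of $\sG'[p]$ is then a filtration by finite flat subgroups. By iterating $F$ and $V^{-1}$, the Dieudonn\'e module of each graded piece is identified with its pullback under a positive power of Frobenius \cite[\S\S2--4]{Oort}. Each piece is therefore numerically flat. So is the Dieudonn\'e module of $\sG'[p]$, and so is its direct summand $\bbM_Z$.
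\end{proof}

\section{Positivity of the Hodge bundle}\label{sec:ample}
\begin{theorem}\label{thm:ample}
Suppose that $\bM$ is semisimple.
\begin{enumerate}
\item Let $C\to X$ be a map from a smooth projective connected curve with $\deg\lambda|_C=0$. Then $\sG$ is constant over $C^{/c}$ for every $c\in C(\bF)$.
\item Suppose that there is no non-constant $C\to X$ such that $\sG$ is constant over every $C^{/c}$. Then $\lambda$ is ample. This applies when $\sG$ is immersive.
\end{enumerate}
\end{theorem}

\subsection{Numerically flat Witt modules}
Let $C^\perf$ be the perfection of $C$, with structure sheaf $\cO$. Call a sheaf of $W(\cO)$-modules \textbf{numerically flat} if it is a finite successive extension of pullbacks of numerically flat bundles from finite levels of the Frobenius tower. Call it \textbf{constant} if it is of the form $W(\cO)\otimes_WQ_0$ with $Q_0$ of finite length.

\begin{lemma}\label{lm:flat}~
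\begin{enumerate}
\item Kernels, images and cokernels of maps between numerically flat modules are numerically flat.
\item If $Q$ is numerically flat, then the length of the fiber $Q\otimes_{W(\cO),c}W$ is independent of $c\in C(\bF)$.
\item A numerically flat submodule of $W(\cO)\otimes_WQ_0$ is induced by a submodule of $Q_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Numerically flat bundles on $C^\perf$ form an abelian category in which every object has finite length. Any map between two of its simple objects is zero or invertible. Part (1) follows from this by induction on lengths and the snake lemma.

Since $\cO=W(\cO)/p$ and $p$ is a non-zero-divisor in both $W(\cO)$ and $W$, we have $\mathrm{Tor}_1^{W(\cO)}(E,W)=0$ for every vector bundle $E$ over $\cO$. So the length in (2) is the sum of the ranks of the graded pieces.

For (3), take a simple subobject of the given submodule. It maps non-trivially to $\cO$, so it is isomorphic to $\cO$. It is therefore generated by a global section of $\cO\otimes_\bF Q_0[p]$. Such a section is constant, as $H^0(C^\perf,\cO)=\bF$. Pass to the quotient and use induction.
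\end{proof}

\subsection{Proof of Theorem~\ref{thm:ample}}
(1) We also write $\bbM$ for the value of the crystal on $W(\cO)$. By Proposition~\ref{prop:hasse}(2), each $\bbM/p^n$ is numerically flat, and so are its Frobenius pullbacks. The cokernel $Q_n$ of the linearization of $F^n$ is killed by $p^n$. By Lemma~\ref{lm:flat}(1), $Q_n/p^i$ is numerically flat for all $n$ and $i$. By Lemma~\ref{lm:flat}(2), the Hodge polygon of $F^n$ at $c$ is independent of $c$. The Newton polygon is the limit of these polygons divided by $n$, so it too is constant on $C$.

By \ref{M2}, $\bM|_C$ has a slope filtration. The map $C\to X$ is defined over a finite field, so \ref{M3} shows that the filtration splits. On the summand of slope $a/b$, the operator $p^{-a}F^b$ defines a unit-root $F^b$-isocrystal. Choosing $\pi_1$-stable lattices in the corresponding representations gives a lattice $\bbM_0$ in the isocrystal $\bM|_C$. After scaling we have
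\[
p^m\bbM_0\subseteq\bbM\subseteq\bbM_0
\]
for some $m$. Replacing $C$ by a connected finite \'etale cover, we may assume that the representations are trivial modulo $p^m$. Then $\bbM_0/p^m$ is constant. The submodule $\bbM/p^m\bbM_0$ is the image of $\bbM/p^m\to\bbM_0/p^m$. By Lemma~\ref{lm:flat}(1) and (3), it is a constant submodule over $C^\perf$.

Now restrict to $\widehat\cO_{C,c}=\bF[[u]]$, which is strictly henselian. The invariants of the operators $p^{-a}F^b$ give a horizontal trivialization of $\bbM_0$ over $W[[u]]$. In this trivialization $F$ is constant, since it commutes with those operators. Modulo $p^m$ the trivialization is the one used above. The map $W[[u]]\to W(\bF[[u]]^\perf)$, $u\mapsto[u]$, is faithfully flat modulo $p^m$. It follows that $\bbM$ is a constant submodule of $\bbM_0$ already over $W[[u]]$. Thus the Dieudonn\'e crystal is constant over $\bF[[u]]$, and so is $\sG$.

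(2) By (1) and Proposition~\ref{prop:hasse}(1), $\lambda$ has positive degree on every curve. We show by induction on $r\geq1$ that $\lambda^r\cdot Z>0$ for every integral $Z\subseteq X$ of dimension $r$. Choose a non-zero section $h$ of some power $\lambda^n|_Z$. Its divisor is non-empty, for otherwise $\lambda$ would have degree $0$ on the curves in $Z$. Hence
\[
n\,\lambda^r\cdot Z=\lambda^{r-1}\cdot\mathrm{div}(h)>0 .
\]
The Nakai--Moishezon criterion shows that $\lambda$ is ample. Finally, if $\sG$ is immersive and $C\to X$ is non-constant, then the classifying map of $C^{/c}$ is non-constant, so $\sG$ is not constant over $C^{/c}$.\qed

\section{Tate-linearity and algebraization}\label{sec:lift}
\begin{ass}\label{ass}
In Sections~\ref{sec:lift}--\ref{sec:existence}, $\sG$ is immersive, it is Tate-linear and $p$-integral at an ordinary point $x$, and $G$ is connected.
\end{ass}
Let $\cG\subseteq\GL(\Lambda)$ be the closure of $G$. Let $\cQ\subseteq\cG$ be the parabolic subgroup stabilizing $\Lambda_1$. Let $N\subseteq\Hom(\Lambda_1,\Lambda_0)$ be the cocharacter lattice of $X^{/x}$. Since $G$ is reductive, $\bM$ is semisimple, and $\lambda$ is ample by Theorem~\ref{thm:ample}.

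\subsection{Spreading out the integral structure}
As $\cG$ is reductive, $\GL(\Lambda)/\cG$ is an affine $\bZ_p$-scheme of finite type \cite[\S9]{Alper}. Its coordinate ring is generated by a finite free subrepresentation. Dualizing, we obtain a representation $R$ of $\GL(\Lambda)$ and a vector $t\in R$ such that the orbit map
\begin{equation}\label{eq:orbit}
\GL(\Lambda)/\cG\longrightarrow R,\qquad g\mapsto gt,
\end{equation}
is a closed immersion. Let $R(\bbM)$ be the crystal associated with $R$. Being fixed by $G$, the vector $t$ extends to a horizontal section $\mathbf t$ of $R(\bbM)[1/p]$.

\begin{lemma}\label{lm:constant}
In the trivialization \eqref{eq:ST}, the section $\mathbf t$ is the constant section $t$. Moreover, $N_{\bQ_p}=\fg^{-1}$.
\end{lemma}
\begin{proof}
On the open unit polydisc, the horizontal section with value $t$ at the origin is $\exp(-\sum_in_i\log q_i)\,t$. It takes the value $t$ at every torsion point. But $\mathbf t-t$ has coordinates in $A_N[1/p]$, and a bounded function that vanishes at all torsion points is zero. So $\mathbf t=t$. It follows that $N$ kills $t$, whence $N_{\bQ_p}\subseteq\fg^{-1}$.

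Conversely, by \eqref{eq:ST} every tensor killed by $N$ extends to a horizontal section over $X^{/x}$. It is therefore fixed by the local monodromy group, which is $\exp(\fg^{-1}_K)$ by \ref{M4}. A unipotent group is the fixer of its invariant tensors, so $\exp(\fg^{-1}_K)\subseteq\exp(N_K)$.
\end{proof}

\begin{proposition}\label{prop:torsor}~
\begin{enumerate}
\item The section $\mathbf t$ is integral. On any flat lift of an open subset of $X$, the isomorphisms $(\Lambda,t)\to(\bbM,\mathbf t)$ form a $\cG$-torsor $\cP$, and $\nabla$ is a connection on $\cP$.
\item The Hodge bundle is a section of the flag bundle $\cP/\cQ$ over $X$.
\item Let $\cU$ be the vector bundle associated with the $\cQ$-representation $\Lie\cG/\Lie\cQ$. Then $\KS$ is an isomorphism $T_X\xrightarrow{\sim}\cU$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $A$ be a $p$-adically complete flat lift of an affine neighborhood of $x$, and identify its completion at $x$ with $A_N$. The map $A/p\to A_N/p$ is injective. So $A\to A_N$ is injective and $A[1/p]\cap A_N=A$. By Lemma~\ref{lm:constant}, $\mathbf t$ is integral over $A$.

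Twisting \eqref{eq:orbit} by the frame bundle of $\bbM_A$ gives a closed subscheme of the vector bundle $R(\bbM_A)$. The section $\mathbf t$ lands in this subscheme over $A_N$, hence over $A$. Its preimage in the frame bundle is thus a $\cG$-torsor. Any other affine open subset of $X$ meets the chosen one in a dense open subset, so the same two injectivity arguments apply to it. Since $\mathbf t$ is horizontal and $\cG$ is the scheme theoretic stabilizer of $t$, the connection preserves $\cP$. This proves (1).

The bundle $\cP/\cQ$ is closed in the Grassmann bundle of $\bbM_X$. By \eqref{eq:ST} and Lemma~\ref{lm:constant}, it contains $\Fil^1$ over $X^{/x}$. As $X$ is integral, this proves (2).

By (1) and (2), $\KS$ factors through the subbundle $\cU\subseteq\mathcal Hom(\Fil^1,\bbM_X/\Fil^1)$. By Lemma~\ref{lm:constant}, $\cU$ has rank $\dim\fg^{-1}=\mathrm{rk}\,N=d$. Since $\KS$ is injective on fibers, (3) follows.
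\end{proof}

\subsection{The canonical lift}
\begin{proposition}\label{prop:lift}
Up to unique isomorphism, there is a unique lift of $(X,\sG)$ to a $p$-divisible group on a smooth projective $W$-scheme $\sX$ whose Hodge bundle is a section of $\cP/\cQ$. The torsor $\cP$ and its connection are algebraic over $\sX$, and $\KS:T_{\sX/W}\to\cU$ is an isomorphism.
\end{proposition}
\begin{proof}
For an open subset $U\subseteq X$, consider pairs $(U_n,\mathrm F_n)$, where $U_n$ is a flat lift of $U$ over $W/p^n$ and $\mathrm F_n$ is a section of $\cP/\cQ$ over $U_n$ that lifts $\Fil^1$. Suppose that $U$ is affine. Then any such pair lifts to $W/p^{n+1}$, since $U$ and $\cP/\cQ$ are smooth.

Let $(U_{n+1},\mathrm F)$ and $(U'_{n+1},\mathrm F')$ be two lifts of the same pair. The isomorphisms $\alpha:U_{n+1}\to U'_{n+1}$ that extend the identity of $U_n$ form a torsor under $H^0(U,T_X)$. The crystal identifies $\alpha^*\cP$ with $\cP$, so we can form the difference
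\[
\delta(\alpha)=\alpha^*\mathrm F'-\mathrm F\in H^0(U,\cU).
\]
Changing $\alpha$ by a vector field $\xi$ changes this identification by $1+p^n\nabla_\xi$. The higher terms of the Taylor series vanish, because $p^{nj}/j!\in p^{n+1}W$ for $j\geq2$ and $p>2$. Hence $\delta(\alpha)$ changes by $\KS(\xi)$, up to a sign convention. By Proposition~\ref{prop:torsor}(3), there is exactly one $\alpha$ with $\delta(\alpha)=0$.

The local lifts therefore glue, and we obtain a unique formal lift of $X$ equipped with a section $\mathrm F$ of $\cP/\cQ$. The line bundle $\det\mathrm F$ lifts the ample bundle $\lambda$, so this formal scheme is the completion of a smooth projective scheme $\sX$. By Grothendieck--Messing theory, lifts of $\sG$ correspond to lifts of the Hodge bundle. Grothendieck's existence theorem algebraizes the $p$-divisible group, the bundle $\bbM$, its connection and $\mathbf t$. The last assertion follows from Nakayama's lemma.
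\end{proof}

\section{Uniformization}\label{sec:unif}
Put $Y=\sX_\bC$ and write $H=\prod_iH_i$ as a product of simple factors. The bundle $\cP$ induces a flat $H$-bundle on $Y$, with a reduction to the parabolic subgroup defined by $\mu$. Let $\fh=\fh^{-1}\oplus\fh^0\oplus\fh^1$ be the Lie algebra of $H$, and let $L\subseteq H$ be the centralizer of $\mu$. The group $L$ acts faithfully on $\fh^{-1}$ and contains the homotheties. Through $\KS$, the tangent bundle $T_Y$ acquires a holomorphic $L$-structure.

Let $\fh_\cP$ be the filtered flat bundle associated with $\fh$. Its graded bundle is the bundle associated with $\fh$ by the $L$-structure, and its Higgs field is the adjoint action of $T_Y\simeq\fh^{-1}$.

\subsection{The canonical bundle}
\begin{lemma}\label{lm:K}
The canonical bundle $K_Y$ is ample.
\end{lemma}
\begin{proof}
Write $\Lambda_{\bQ_p}=\bigoplus_jV_j$ as a sum of irreducible representations of $G$. The $\cG$-stable lattice $\Lambda\cap V_j$ defines a subcrystal of $\bbM$. It is locally a direct summand and its isocrystal is stable under Frobenius, so it is a Dieudonn\'e crystal. Let $\lambda_j$ be the Hodge line bundle of the corresponding $p$-divisible group. It is associated with the character $\det(V_j\cap\Lambda_1)$ of $\cQ$, so it extends to $\sX$. By Proposition~\ref{prop:hasse}, $\lambda_j$ is nef on $X$, hence on $Y$. Also $\lambda=\sum_j\lambda_j$.

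Write $T_Y=\bigoplus_iT_i$ according to the factors $H_i$, and put $\kappa_i=-c_1(T_i)$. Characters of $G$ give flat line bundles, which are numerically trivial. Modulo these, the characters defining the $\kappa_i$ form a rational basis of the character group of $\cQ_\bC$. Expressing $\det(V_j\cap\Lambda_1)$ in this basis gives
\[
\lambda_j\equiv\sum_ia_{ij}\kappa_i .
\]
On the flag variety $\cG/\cQ$, this character defines the pullback of $\cO(-1)$ from the Grassmannian of $V_j$. Hence $a_{ij}\geq0$, with strict inequality exactly when $\Lie H_i$ acts non-trivially on $V_j$.

An absolutely irreducible constituent of $V_j$ has at most two weights under $\mu$, so at most one $\Lie H_i$ acts non-trivially on it. The constituents are Galois conjugate over $\bQ_p$, and $\mu$ is defined over $\bQ_p$. Therefore the set $\{i:a_{ij}>0\}$ is either empty or a single Galois orbit, on which $a_{ij}$ is constant. Every orbit occurs, since the representation $\Lambda$ is faithful. It follows that $K_Y=\sum_i\kappa_i\equiv\sum_jc_j\lambda_j$ with all $c_j>0$. So $K_Y-\varepsilon\lambda$ is nef for small $\varepsilon>0$, and $K_Y$ is ample.
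\end{proof}

\subsection{The K\"ahler--Einstein metric}
\begin{theorem}\label{thm:unif}
We have $Y(\bC)\simeq\Gamma\backslash\cD$ for a torsion-free cocompact lattice $\Gamma\subseteq\mathrm{Aut}(\cD)^\circ$, and the $L$-structure on $Y$ is induced by the invariant one on $\cD$. Every irreducible factor of $\Gamma$ of real rank at least $2$ is arithmetic.
\end{theorem}
Here the irreducible factors of $\Gamma$ are those of a finite index subgroup that is a product of irreducible lattices.
\begin{proof}
By Lemma~\ref{lm:K} and the Aubin--Yau theorem, $Y$ has a K\"ahler metric $g$ with $\mathrm{Ric}(g)=-g$. The group $L$ is reductive and contains the homotheties. So the $L$-structure is cut out by finitely many holomorphic sections of the bundles $T_Y^{\otimes a}\otimes\Omega_Y^{\otimes a}$. These bundles have zero mean curvature, so the sections are parallel by Bochner's formula. Thus, in an $L$-frame at a base point, the holonomy group $\Hol$ lies in $L$.

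Choose a maximal compact subgroup $L_c\subseteq L$ containing $\Hol$. It is a maximal compact subgroup of a connected real form $H_0$ of $H$ with $H_0/L_c\simeq\cD$. The invariant metric on $\cD$ with Einstein constant $-1$ gives an $L_c$-invariant Hermitian form $g_0$ on $\fh^{-1}$.

We claim that these choices can be made so that $g_0=g$ at the base point. Let $\fh^{-1}=\bigoplus_aE_a$ be given by the de Rham decomposition of the universal cover of $Y$. There is no flat factor, so the $E_a$ are pairwise non-isomorphic irreducible representations of $\Hol^\circ$. By Schur's lemma, $g_0=\sum_ac_a\,g|_{E_a}$ with $c_a>0$. The contraction of the curvature with the K\"ahler form of the $a$-th factor lies in $\Lie\Hol$. By the Einstein condition, it is a non-zero multiple of $\sqrt{-1}\,\mathrm{id}_{E_a}$. Hence $\mathrm{id}_{E_a}\in\Lie L$, and $\sum_a\sqrt{c_a}\,\mathrm{id}_{E_a}\in L$. Transporting $L_c$, $H_0$ and $g_0$ by this element proves the claim.

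We now have $\Hol\subseteq L\cap\mathrm U(g)=L_c$, so the Levi-Civita connection is a connection on an $L_c$-structure. Adding the soldering form gives a connection $D$ on the associated $H_0$-bundle. Since the torsion vanishes, the curvature of $D$ is
\[
\Theta=\mathrm R-\mathrm R_0,
\]
where $\mathrm R$ is the curvature tensor of $Y$ and $\mathrm R_0$ is that of $\cD$. This is a $(1,1)$-form with values in $\Lie L_c$. It is primitive, because $\mathrm R$ and $\mathrm R_0$ have the same Ricci tensor.

If $d=1$, then $\Theta=0$. Suppose that $d\geq2$. The trace form of the representation $\fh$ is definite on $\Lie L_c$. Hence $\|\Theta\|_{L^2}^2$ is a non-zero constant multiple of $\ch_2(\mathrm{gr}\,\fh_\cP)\cdot K_Y^{d-2}$. This number vanishes, because $\fh_\cP$ is flat. So again $\Theta=0$.

The developing map of $D$ is a holomorphic local isometry from the universal cover of $Y$ to $\cD$, and it respects the $L$-structures. By completeness it is an isomorphism. The last assertion is Margulis' arithmeticity theorem \cite[Chapter IX]{Mar}.
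\end{proof}

The irreducible bounded symmetric domains of rank one are the complex balls. Theorem~\ref{thmA} therefore follows from Proposition~\ref{prop:lift} and Theorem~\ref{thm:unif}.

\section{Construction of the abelian scheme}\label{sec:existence}
\begin{theorem}\label{thm:existence}
In addition to Assumption~\ref{ass}, suppose that
\begin{enumerate}[label=(\alph*)]
\item every irreducible factor of $\Gamma$ has real rank at least $2$;
\item $H=G_\bC^\ad$, and every non-trivial irreducible constituent of $\Lambda_\bC$ under $G_\bC^\der$ is one of the following: the standard representation of a factor of type $A$, or its dual; the spin representation of a factor of type $B$; the standard representation of a factor of type $C$.
\end{enumerate}
Then there are a smooth projective alteration $X'\to X$ and an abelian scheme $B/X'$ such that $\sG_{X'}$ is an isogeny factor of $B[p^\infty]$.
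\end{theorem}
Under the hypotheses of Theorem~\ref{thmB}, every factor of $\cD$ has rank at least $2$, which gives (a). The classification of representations with two weights \cite[1.3.9]{De} gives (b). So Theorem~\ref{thmB} is a special case.

\subsection{Identifying the connection}
Let $\fh_D$ be the flat bundle defined by $D$. It underlies a polarized complex variation of Hodge structure with monodromy $\Gamma\subseteq H(\bC)$. By Theorem~\ref{thm:unif}, $\fh_\cP$ and $\fh_D$ have the same graded Higgs bundle.

\begin{lemma}\label{lm:rigid}
The monodromy representation $\Gamma\to H(\bC)$ of $\cP$ is conjugate to the inclusion.
\end{lemma}
\begin{proof}
By (a) and \cite[Chapter IX]{Mar}, we have $H^1(\Gamma,E)=0$ for every finite dimensional complex representation $E$. The reducible case follows from the irreducible one by the Hochschild--Serre sequence.

Let $\mathrm{DR}$ be the filtered de Rham complex of $\mathcal Hom(\fh_\cP,\fh_D)$. Its associated graded is the Higgs complex of the variation $\mathcal End(\fh_D)$. By Hodge theory, the first cohomology of that complex is $H^1(\Gamma,\End\fh)=0$. Hence $H^1(\Fil^1\mathrm{DR})=0$. So the identity of the graded Higgs bundle lifts to a filtered horizontal map $\phi:\fh_\cP\to\fh_D$, which is an isomorphism.

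Transport the Lie bracket of $\fh_\cP$ by $\phi$. Its difference with the bracket of $\fh_D$ is a flat tensor lying in $\Fil^1$. By Borel density, flat tensors are $H$-invariant, so they have weight $0$ under $\mu$. The difference therefore vanishes. In frames that induce the same $L$-frame, $\phi$ is thus a unipotent automorphism of the Lie algebra $\fh$. Such an automorphism is inner.
\end{proof}

Write $\bM=\bM'\oplus\bM''$, where $\bM''$ corresponds to the $G^\der$-invariants. Let $M'$ and $M''$ be the corresponding flat bundles on $\sX_K$.

\begin{lemma}\label{lm:char0}
There are a finite extension $K'/K$, a finite \'etale cover $Y'\to\sX_{K'}$, and an abelian scheme $B/Y'$ pulled back from a compact Shimura variety of Hodge type, such that $M''_{Y'}$ is a trivial flat bundle and there is a horizontal injection
\[
\iota:M'_{Y'}\hookrightarrow H^1_{\mathrm{dR}}(B/Y').
\]
\end{lemma}
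\begin{proof}
By arithmeticity there is an adjoint $\bQ$-group $\bbH$, with no compact $\bQ$-factor, such that $\bbH(\bR)^\circ$ is the product of $H_0$ with a compact group and $\Gamma$ is commensurable with the projection of $\bbH(\bZ)$. All simple factors of $\bbH_\bC$ are of type $A$, $B$ or $C$. Deligne's construction \cite[2.3.7--2.3.10]{De} gives a Shimura datum of Hodge type with adjoint group $\bbH$, whose symplectic representation contains each representation listed in (b) when restricted to the derived group.

A finite index subgroup $\Gamma'\subseteq\Gamma$ lifts to an arithmetic subgroup of the simply connected cover of $\bbH$. After shrinking $\Gamma'$, the variety $Y'_\bC=\Gamma'\backslash\cD$ is finite \'etale over a connected component $S$ of the Shimura variety. In particular $S$ is compact. Let $B$ be the pullback of the universal abelian scheme.

By Lemma~\ref{lm:rigid}, the monodromy of $\cP$ on an irreducible constituent of $\Lambda_\bC$ is the corresponding representation of the simply connected group, twisted by a character of $\Gamma'$. This character has finite order, since $H^1(\Gamma',\bC)=0$. After shrinking $\Gamma'$ again and replacing $B$ by a power, we obtain the lemma over $\bC$.

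The cover $Y'_\bC\to S$ descends to $\overline\bQ$, and the cover $Y'_\bC\to Y$ descends to $\overline K$. The identification of the two resulting $\overline K$-models is defined over $\overline K$, because $Y'_\bC$ has finitely many automorphisms. Horizontal maps commute with extension of the ground field. So all the data can be found over a finite extension of $K$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:existence}}
We first reduce $B$ modulo $p$. By Zarhin's trick and a further \'etale cover, we may assume that $B$ is principally polarized and has a level structure prime to $p$. Let $\sA_g$ be the corresponding moduli scheme over $\cO_{K'}$. Since $S$ is compact, the closure of its image in $\sA_g$ is proper over $\cO_{K'}$ \cite[Corollary 4.1.7]{MP}.

Let $\mathscr Y$ be the normalization of $\sX_{\cO_{K'}}\times\sA_g$ in $Y'$. It is proper, it surjects onto $\sX_{\cO_{K'}}$, and $B$ extends over it. By Epp's theorem \cite{Epp}, after enlarging $K'$ its special fiber is generically reduced. Choose a component of the special fiber that dominates $X$, and a dense open subset $U$ of it along which $\mathscr Y$ is smooth. Let $X'$ be a smooth projective alteration of this component, and let $U'\subseteq X'$ be the preimage of $U$. Write $\bM_B$ for the Dieudonn\'e isocrystal of $B$ on $X'$.

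Restrict Lemma~\ref{lm:char0} to the tube of $U$ in $\mathscr Y$ and pull back to $U'$. We find that $\bM''$ is a trivial isocrystal on $U'$. We also find that $\iota$ gives an injective map in $\Phi\otimes_KK'$, where
\[
\Phi=\Hom_{\mathrm{Isoc}(U')}(\bM',\bM_B).
\]
The space $\Phi$ is a finite dimensional $F$-isocrystal over $\bF$. The evaluation map $\Phi\otimes\bM'\to\bM_B$ is a map of $F$-isocrystals on $U'$, so it extends to $X'$ by \ref{M1}.

We claim that $\Phi$ has slope $0$. Let $\Phi_s\neq0$ be an isoclinic summand of slope $s$. Take a point of $X'$ above $x$, and write $V'=V'_0\oplus V'_1$ for the slope decomposition of the fiber of $\bM'$ at this point. The evaluation map is non-zero on $\Phi_s\otimes V'$, and its kernel is stable under $G^\der_K$ by \eqref{eq:der} and \ref{M1}. By (b), both weights of $\mu$ occur in every irreducible constituent of $V'$. So each of $V'_0$ and $V'_1$ generates $V'$ under $G^\der_K$. The kernel therefore contains neither $\Phi_s\otimes V'_0$ nor $\Phi_s\otimes V'_1$. Hence both $s$ and $s+1$ are slopes of $\bM_B$. These slopes lie in $[0,1]$, so $s=0$.

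By the Dieudonn\'e--Manin classification, $\Phi$ is spanned by its Frobenius invariants. Injectivity is a Zariski open condition on $\Phi$, and it is satisfied by $\iota$ over $K'$. So there is an injection of $F$-isocrystals $\bM'\to\bM_B$ on $X'$. It splits by \ref{M3}.

Finally, $\bM''$ is a constant $F$-isocrystal on $U'$, hence on $X'$ by \ref{M1}. Its slopes lie in $\{0,1\}$, so it is a summand of the isocrystal of a power of an ordinary elliptic curve. After multiplying $B$ by this constant abelian variety, $\bM$ is a direct summand of $\bM_B$. The theorem follows from the full faithfulness of the Dieudonn\'e functor.\qed

\section{Examples}\label{sec:examples}
\begin{example}\label{ex:abelian}
Let $X$ be an ordinary abelian variety. Let $\sG$ be the $p$-divisible group of the $1$-motive $[\bZ\to X\times X]$ over $X$ given by the diagonal section. At every point $y$, the classifying map identifies $X^{/y}$ with the formal subtorus of extensions of $\bQ_p/\bZ_p$ by the formal group of $X$. So $\sG$ is immersive and Tate-linear, but $\lambda$ is trivial. Thus semisimplicity cannot be dropped from Theorem~\ref{thmC}.
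\end{example}

\begin{example}\label{ex:ball}
Take a cocompact non-arithmetic lattice of Deligne and Mostow in $\mathrm{PU}(2,1)$ \cite{DM}, and let $\Gamma$ be a sufficiently small subgroup of finite index. The ball quotient $\Gamma\backslash\cD$ carries an abelian scheme with an action of a cyclotomic ring $\bZ[\zeta]$. One eigenspace in its cohomology is the uniformizing variation of rank $3$.

Spread these data out over a finitely generated subring of $\bC$ containing $\zeta$, over which the Kodaira--Spencer map of this eigenspace is an isomorphism. For infinitely many $p$ this ring embeds in $\bZ_p$. Choose $\overline K\hookrightarrow\bC$ compatibly with such an embedding. For $p$ large, the eigenspace then gives a $p$-divisible group of height $3$ on the special fiber, which is everywhere a universal deformation. It is therefore immersive, generically ordinary and Tate-linear.

Its monodromy group is reductive by \ref{M3}, and it contains $\mu$ and $\exp\Hom(\Lambda_1,\Lambda_0)$. So it equals $\GL_3$, and the $p$-divisible group is $p$-integral. By the uniqueness in Proposition~\ref{prop:lift}, the canonical lift is the ball quotient that we started with. Thus the lattice in Theorem~\ref{thmA} need not be arithmetic.
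\end{example}

\end{document}
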